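\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cx}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\quat}{{\mathbb H}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\z}{{\mathfrak z}}
\newcommand{\NF}{\operatorname{NF}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Complete hypercomplexifications]{Complete hypercomplexifications, entire Grauert tubes and nonnegative cross-curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study when the adapted complex structure on $TX$, and the $SO(3)$-invariant hyperk\"ahler metric built from it, exist globally. We show that completeness of the hyperk\"ahler metric forces the Grauert tube of $X$ to be entire, and that every manifold with an entire Grauert tube has nonnegative cross-curvature, hence satisfies the Ma--Trudinger--Wang condition. We then construct complete hyperk\"ahler metrics of this kind from Nahm's equations with a pole. They yield nonnegatively curved metrics on the complements of the Radon--Hurwitz vector fields in the tangent bundles of spheres, and closed manifolds of nonnegative cross-curvature which are not Riemannian quotients of Lie groups. Finally, we show that the twistor space of a closed manifold with an entire tube is globally defined, and that the tube is an Oka manifold.
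\end{abstract}

\maketitle

Let $(X,g)$ be a complete real-analytic Riemannian manifold of dimension $n$. Every geodesic $\gamma$ extends to a map $\cx\to TX$, $\sigma+i\tau\mapsto\tau\dot\gamma(\sigma)$, and a complex structure is \emph{adapted} if all these maps are holomorphic. Such a structure exists near the zero section \cite{LSz,Sz,GSt}. If it exists on all of $TX$, one says that $X$ has an \emph{entire Grauert tube}. The basic restriction is:

\begin{theorem}[\cite{LSz}]\label{LS}
A manifold with an entire Grauert tube has nonnegative sectional curvature.
\end{theorem}

R. Bielawski \cite{B1} complexified a second time. He constructed a hyperk\"ahler metric near $X$ in $TTX$, with an action of $SO(3)$ which rotates the complex structures and fixes $X$. His model is Kronheimer's metric on $T^*G^\cx$ \cite{Kr}, where $X$ is a compact Lie group $G$. That metric is complete, whereas the general construction only gives a germ. This paper is about the manifolds for which the germ extends to a complete metric.

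Call an isometric action of $Sp(1)$ on a hyperk\"ahler manifold \emph{rotating} if it preserves the span of the complex structures $I_1,I_2,I_3$ and acts on it as $SO(3)$. By a \emph{complete hypercomplexification} of $X$ we mean a complete hyperk\"ahler manifold of dimension $4n$ with a rotating action, such that $X$ is isometric to a component of the fixed point set. Its germ along $X$ is the one constructed in \cite{B1} (Remark \ref{germ}).

\begin{theorem}\label{A}
If $X$ has a complete hypercomplexification, then its Grauert tube is entire.
\end{theorem}

We next strengthen Theorem \ref{LS}. For $x\in X$ let $\NF_x$ be the set of $v\in T_xX$ such that the geodesic $\exp(tv)$, $0\le t\le1$, contains no point conjugate to $x$. For $v\in\NF_x$ define a symmetric operator on $T_xX$ by $A(v)\xi=-\dot J(0)$, where $J$ is the Jacobi field with $J(0)=\xi$, $J(1)=0$. Inside the cut locus, $A(v)$ is the Hessian at $x$ of $\frac12d(\cdot,\exp v)^2$. The \emph{cross-curvature} is
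$$
{\mathfrak S}_v(\xi,\eta)=-\frac32\,\frac{d^2}{ds^2}\Big|_{s=0}\langle A(v+s\eta)\xi,\xi\rangle .
$$
At $v=0$ it equals $\langle R(\xi,\eta)\eta,\xi\rangle$. Its nonnegativity for $\xi\perp\eta$ is the weak Ma--Trudinger--Wang condition, which governs the regularity of optimal transport \cite{MTW,Lo}. It is much more restrictive than nonnegative sectional curvature.

\begin{theorem}\label{B}
If $X$ has an entire Grauert tube, then every $\NF_x$ is convex and ${\mathfrak S}_v(\xi,\eta)\ge0$ for all $v\in\NF_x$ and all $\xi,\eta\in T_xX$.
\end{theorem}

For closed $X$, the recent preprints \cite{O1,O2} then give convex injectivity domains and H\"older continuous optimal transport maps between densities bounded above and below. The inequalities previously extracted from an entire tube, such as those of Aguilar \cite{Ag2}, concern one geodesic at a time. Theorem \ref{B} differentiates across geodesics, and its proof follows the pattern of G{\aa}rding's theorem on hyperbolic polynomials \cite{Ga}.

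The classical examples of all three properties are Riemannian quotients of Lie groups with bi-invariant metrics: see \cite{DS} for hyperk\"ahler metrics, \cite{Ag1} for entire tubes and \cite{KM,LPZ} for cross-curvature. Theorems \ref{A} and \ref{B} give another way to construct nonnegatively curved manifolds, namely as fixed point sets in hyperk\"ahler manifolds. Let $E_1,\dots,E_{m-1}$ be anticommuting orthogonal complex structures on $\R^l$, with $1\le m\le l-2$, and put $E_0=1$. The vector fields $E_1x,\dots,E_{m-1}x$ on $S^{l-1}$ have the orthogonal complement
$$
\mathcal E=\{(x,y)\in S^{l-1}\times\R^l;\ \langle E_ix,y\rangle=0,\ i=0,\dots,m-1\},
$$
a vector bundle of rank $l-m$. Its sphere bundle $S(\mathcal E)$ is a focal manifold of Ferus, Karcher and M\"unzner \cite{FKM}.

\begin{theorem}\label{C}
Both $\mathcal E$ and $S(\mathcal E)$ carry complete metrics which have complete hypercomplexifications, and hence nonnegative cross-curvature. If $m\ge5$ and $\R^l$ is a sum of at least four irreducible Clifford modules, then this metric on $S(\mathcal E)$ is not the base of a Riemannian submersion from a Lie group with a bi-invariant metric.
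\end{theorem}

Cheeger and Gromoll \cite{CG} asked whether every vector bundle over a sphere has a complete metric of nonnegative curvature. This is known for homogeneous bundles, after adding a trivial bundle of large rank \cite{Ri}, and over some spheres of low dimension \cite{GZ}. Theorem \ref{C} adds the bundles $\mathcal E$, infinitely many of which are not homogeneous and have no nowhere vanishing section (Remark \ref{adams}). As far as we know, it also gives the first closed manifolds of nonnegative cross-curvature whose metrics do not arise by Riemannian submersion from Lie groups.

We do not prove the converse of Theorem \ref{A}. We do prove its complex-analytic half.

\begin{theorem}\label{D}
Let $X$ be closed, with an entire Grauert tube $M$. Then the geodesic flow extends to a holomorphic action of $\cx$ on $T^*M$, so the twistor space of \cite{B1} extends to a holomorphic fibre bundle over $\cx P^1$ with fibre $T^*M$. Moreover, $M$ is an Oka manifold.
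\end{theorem}

What is missing for the converse is a real twistor line, with positive definite metric, through every point of this bundle.

\section{Fixed points of rotations}\label{fixed}

Let $W$ be a complete hypercomplexification of $X$, with K\"ahler forms $\omega_a=\langle I_a\cdot,\cdot\rangle$. Note that a component of the fixed point set is closed and totally geodesic in an Einstein manifold, so it is automatically complete and real-analytic.

Choose generators $K_1,K_2,K_3$ of the action with $L_{K_a}I_b=-\epsilon_{abc}I_c$. Then $[K_a,K_b]=-\epsilon_{abc}K_c$. Since $L_KI=[I,\nabla K]$ for a parallel $I$, we have
\begin{equation}\label{nablaK}
\nabla K_a=\tfrac12I_a+B_a,
\end{equation}
where $B_a$ is skew-symmetric and commutes with $I_1,I_2,I_3$. For $v\in T_xX$ we have $\nabla_vK_a=0$, so $B_av=-\frac12I_av$ and
\begin{equation}\label{atX}
\nabla_{I_bv}K_a=\epsilon_{abc}I_cv .
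\end{equation}
The image of the skew-symmetric operator $\nabla K_a$ is orthogonal to its kernel. Hence $I_cT_xX\perp T_xX$ for each $c$, and by counting dimensions $T_xW$ is the orthogonal sum of $T_xX$ and the three spaces $I_cT_xX$.

Let $N$ be the component of the zero set of $K_1$ which contains $X$. It is complete and totally geodesic, and $\nabla K_1$ is parallel along it. By \eqref{atX}, $N$ is an $I_1$-complex submanifold of real dimension $2n$, its normal bundle is $I_2TN$, and $\nabla K_1=I_1$ on the normal bundle. On $N$ the bracket relations give $K_3=\nabla_{K_2}K_1$ and $K_2=-\nabla_{K_3}K_1$. Thus $K_2$ is normal to $N$ and
\begin{equation}\label{K3}
K_3=I_1K_2\quad\text{on }N.
\end{equation}
In particular $V=-I_2K_2$ is tangent to $N$.

\begin{proposition}\label{V}
On $N$ we have $\nabla_VV=V$, $V=\operatorname{grad}\frac12|V|^2$ and $L_V\omega_1=\omega_1$. At points of $X$, $\nabla V$ is the orthogonal projection of $TN$ onto $I_1TX$.
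\end{proposition}
\begin{proof}
By \eqref{nablaK}, $\nabla V=\frac12+S$ with $S=-I_2B_2$. The operator $S$ is symmetric and anticommutes with $I_1$, which gives $L_V\omega_1=\omega_1$.

Differentiating \eqref{K3} along $V$ gives $B_3V=I_1B_2V$, that is, $B_3K_2=-I_1B_2K_2$. On $N$ we also have $[K_2,K_3]=-K_1=0$, which by \eqref{nablaK} and \eqref{K3} reads
$$
\tfrac12I_3K_2+B_3K_2=-\tfrac12I_3K_2+I_1B_2K_2 .
$$
Together these identities yield $B_2K_2=\frac12I_2K_2$. Hence $SV=\frac12V$ and $\nabla_VV=V$. As $\nabla V$ is symmetric, $V$ is the gradient of $\frac12|V|^2$. The last assertion follows from \eqref{atX}.
\end{proof}

Define $\Psi:TX\to N$ by $\Psi(v)=\exp(I_1v)$, using the exponential map of $N$. Theorem \ref{A} is contained in the following statement.

\begin{proposition}
The map $\Psi$ is a local diffeomorphism, and $\Psi^*I_1$ is an adapted complex structure on $TX$.
\end{proposition}
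\begin{proof}
If $\beta(t)$ is an integral curve of $V$, then $\nabla_VV=V$ means that $c(s)=\beta(\log s)$ is a geodesic, with $V(c(s))=s\dot c(s)$. Since $N$ is complete, $c$ extends to $\R$, and $V(c(0))=0$. Differentiating at $s=0$ gives $\nabla_{\dot c(0)}V=\dot c(0)$.

Suppose that $c(1)$ is close to a point $x\in X$. The speed of $c$ is $|V(c(1))|$, so $c(0)$ is also close to $x$. By Proposition \ref{V} the zeros of $V$ near $x$ lie on $X$, and therefore $c(0)\in X$ and $\dot c(0)\in I_1TX$. Now $\Psi$ is a diffeomorphism near the point $x$ of the zero section. It follows that $d\Psi$ maps the Euler field $\mathsf E$ of $TX$ to $V$ near the zero section. By the previous paragraph this persists along each ray, so $d\Psi(\mathsf E)=V$ everywhere. Also $|V|\circ\Psi=|v|$.

The closed form $\alpha=\Psi^*\omega_1$ thus satisfies $L_{\mathsf E}\alpha=\alpha$. Hence $\alpha=d\theta$, where $\theta=i_{\mathsf E}\alpha$ is smooth, homogeneous of degree one, and zero along the zero section. In local coordinates such a form is $\sum a_{ij}(x)v^jdx^i$. Along the zero section
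$$
a_{ij}=\alpha(\partial_{v^j},\partial_{x^i})=\omega_1(I_1\partial_j,\partial_i)=-g_{ij}.
$$
So $\alpha$ is the canonical symplectic form of $TX$. In particular $\Psi$ is a local diffeomorphism, and $J=\Psi^*I_1$ is a complex structure on $TX$.

For the K\"ahler metric $\alpha(\cdot,J\cdot)$, the field $\mathsf E$ is the gradient of $\frac12|v|^2$. The geodesic spray $\mathsf S$ is the Hamiltonian field of the same function, so $J\mathsf S=\mathsf E$. For $\tau\ne0$ the map $\sigma+i\tau\mapsto\tau\dot\gamma(\sigma)$ sends $\partial_\sigma$ to $\mathsf S/\tau$ and $\partial_\tau$ to $\mathsf E/\tau$. It is therefore holomorphic.
\end{proof}

\begin{remark}\label{germ}
The proof identifies the metric of $N$ near $X$ with the K\"ahler metric of the Grauert tube. A hyperk\"ahler metric with a circle action such as that of $K_1$ is determined near $N$ by the metric of $N$ \cite{Fe,Ka}. So $W$ agrees near $X$ with the metric of \cite{B1}. Conversely, suppose that the germ of \cite{B1} extends to a complete metric. Its Killing fields extend to the universal cover \cite{No}, which becomes a complete hypercomplexification of a manifold with the same universal cover as $X$. The tube of $X$ is then entire.
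\end{remark}

\section{Cross-curvature}\label{cross}

Let $X$ have an entire Grauert tube $M=TX$. Fix $x\in X$ and $v\in T_xX$, and write $\gamma$ both for the geodesic $\exp(tv)$ and for its holomorphic extension $\cx\to M$. Let $Y(t),Z(t):T_xX\to T_{\gamma(t)}X$ be the solutions of the Jacobi equation with
$$
Y(0)=1,\quad \dot Y(0)=0,\qquad Z(0)=0,\quad\dot Z(0)=1 .
$$
The matrix $f=Y^{-1}Z$ is symmetric, $f(t)=t+O(t^3)$, and
\begin{equation}\label{Af}
A(sv)=sZ(s)^{-1}Y(s)=sf(s)^{-1}\qquad\text{for } sv\in\NF_x .
\end{equation}
We recall the following result of Lempert and Sz\H{o}ke \cite{LSz}, with its proof.

\begin{proposition}\label{nev}
The matrix $f$ extends meromorphically to $\cx$. It is holomorphic off $\R$, and $\im f(t)>0$ for $\im t>0$. The columns of $Y$ and $Z$ extend to holomorphic sections of $\gamma^*T^{1,0}M$, and those of $Y$ form a frame off $\R$.
\end{proposition}
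\begin{proof}
A Jacobi field comes from a variation through geodesics, hence from a variation through holomorphic maps $\cx\to M$. So its $(1,0)$-part extends holomorphically. Let $\mathcal J$ be the symplectic space of Jacobi fields, and $L_t$ the kernel of the surjective evaluation map $\mathcal J\otimes\cx\to T^{1,0}_{\gamma(t)}M$. The subspace $L_t$ is Lagrangian for real $t$, and so for all $t$.

For $\im t>0$, evaluation at $t$ is a diffeomorphism from the space of geodesics to $M$, so $L_t\cap\bar L_t=0$. The Hermitian form induced on $L_t$ by the symplectic form is then nondegenerate. Where $f$ is finite, $L_t=\{Za-Yf(t)a\}$, and this form is a fixed nonzero multiple of $\im f(t)$. It is definite for $t=i\varepsilon$ with $\varepsilon$ small, hence throughout the upper half-plane. Consequently $L_t$ is transverse to the complexified real Lagrangian subspace spanned by the columns of $Y$. This proves the assertions for $\im t>0$, and the lower half-plane is treated in the same way.
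\end{proof}

By \eqref{Af}, this controls $A$ on lines through the origin of $T_xX$. The next lemma passes from these lines to all lines.

Let $C\subset\R^{n+1}$ be a connected open cone, and let $\varphi:C\to\R$ be real-analytic and homogeneous of degree one. We call $e\in C$ a \emph{Pick point} if for every $y\in\R^{n+1}$ there is a compactly supported positive measure $\mu$ on $\R$ such that, for small $s$,
\begin{equation}\label{pick}
\varphi(e+sy)=\varphi(e)+s\,d\varphi_e(y)-s^2\int\frac{d\mu(\tau)}{1-s\tau}.
\end{equation}
By Herglotz's theorem, this holds if and only if the function $t\mapsto\varphi(y+te)-t\varphi(e)$, defined for large $t$, extends holomorphically to the upper half-plane with nonnegative imaginary part. At a Pick point the Hessian of $\varphi$ is negative semidefinite.

\begin{lemma}\label{garding}
If one point of $C$ is a Pick point, then all points of $C$ are.
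\end{lemma}
\begin{proof}
Condition \eqref{pick} says that the numbers $-D^{k+2}\varphi_e(y,\dots,y)/(k+2)!$, $k\ge0$, form a moment sequence. Compactness of the support is automatic, as they grow at most exponentially. By Hamburger's theorem this amounts to the positive semidefiniteness of their Hankel matrices. Hence the set of Pick points is closed, and it remains to show that it is open.

Let $e$ be a Pick point. Choose linear coordinates $(\lambda,w)\in\R\times\R^n$ with $e=(1,0)$, and subtract $d\varphi_e$ from $\varphi$. Near the ray through $e$ we then have
\begin{equation}\label{series}
\varphi(\lambda,w)=-\sum_{k\ge0}q_k(w)\lambda^{-k-1},
\end{equation}
where $q_k$ is a homogeneous polynomial of degree $k+2$. There are constants $c,r>0$ with $|q_k(w)|\le cr^k|w|^{k+2}$ for $w\in\cx^n$. So the series converges on $D=\{|\lambda|>r|w|\}\subset\cx^{n+1}$, and we denote its sum by $\varphi$ as well. For real $w$, \eqref{pick} gives $q_k(w)=\int\tau^kd\mu_w$ with $\mu_w\ge0$.

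Consider the entire function
$$
\psi(w)=\sum_{k\ge0}\frac{(-i)^k}{k!}q_k(w).
$$
It satisfies $|\psi(w)|\le c|w|^2e^{r|w|}$. For real $w$ it equals $\int e^{-i\tau}d\mu_w$, so that $|\psi(w)|\le q_0(w)\le c|w|^2$. Given $a,b\in\R^n$, apply the Phragm\'en--Lindel\"of principle in the upper half-plane to $z\mapsto\psi(a+zb)/(1+|a|-iz|b|)^2$, and put $z=i$. We obtain
$$
|\psi(w)|\le c'(1+|w|)^2e^{r|\im w|},\qquad w\in\cx^n .
$$
Therefore
$$
\tilde\varphi(\lambda,w)=i\int_0^\infty e^{i\lambda s}s^{-2}\psi(sw)\,ds
$$
is holomorphic on the tube $T=\{\im\lambda>r|\im w|\}$. Termwise integration shows that $\tilde\varphi=\varphi$ where $\im\lambda>r|w|$. For fixed $\lambda$, a nonempty slice of $T\cap D$ is a convex neighbourhood of $w=0$, so $\tilde\varphi=\varphi$ on $T\cap D$. For real $w$ and $\im\lambda>0$ we have
\begin{equation}\label{pos}
\tilde\varphi(\lambda,w)=-\int\frac{d\mu_w(\tau)}{\lambda-\tau},\qquad\text{so}\quad\im\tilde\varphi(\lambda,w)\ge0 .
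\end{equation}

Now let $e'=(1,w_0)$ be a real point close to $e$, with $r|w_0|<1$. For $y\in\R^{n+1}$ and $\varepsilon>0$ put
$$
h_\varepsilon(t)=\tilde\varphi(y+i\varepsilon e+te')-t\varphi(e'),\qquad\im t\ge0 .
$$
The argument of $\tilde\varphi$ lies in $T$, and for large $|t|$ it also lies in $D$. There, by homogeneity of \eqref{series},
$$
h_\varepsilon(t)=t\varphi\bigl(e'+(y+i\varepsilon e)/t\bigr)-t\varphi(e')=O(1).
$$
Thus $h_\varepsilon$ is a bounded holomorphic function on the closed upper half-plane. By \eqref{pos} its imaginary part is nonnegative on $\R$, and hence everywhere. Letting $\varepsilon\to0$, we see that $\tilde\varphi(y+te')-t\varphi(e')$ has nonnegative imaginary part for $\im t>0$. For large $t$ this function continues $\varphi(y+te')-t\varphi(e')$. So $e'$ is a Pick point, and by homogeneity so is every point near $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
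The set $\NF_x$ is open and star-shaped, and $A$ is real-analytic on it. Fix $\xi\in T_xX$ and put
$$
\varphi(\lambda,v)=\lambda\langle A(v/\lambda)\xi,\xi\rangle\quad\text{on}\quad C=\{(\lambda,v);\ \lambda>0,\ v/\lambda\in\NF_x\}.
$$
By \eqref{Af}, $\varphi(\lambda,v)=\langle f(1/\lambda)^{-1}\xi,\xi\rangle$, where $f$ belongs to the geodesic $\exp(tv)$. By Proposition \ref{nev}, for fixed $v$ this function extends to $\im\lambda>0$ with nonnegative imaginary part. It equals $\lambda|\xi|^2+O(1/\lambda)$ at infinity, so Herglotz's theorem shows that $(1,0)$ is a Pick point. By Lemma \ref{garding} the Hessian of $\varphi$ is negative semidefinite throughout $C$. Restricting to $\lambda=1$ gives ${\mathfrak S}\ge0$.

Thus $A$ is concave on every segment contained in $\NF_x$. Since $A(0)=1$ and $dA_0=0$, it follows that $A\le1$.

Suppose that $\NF_x$ is not convex. After scaling, we find $v,w\in\NF_x$ and $u\in[v,w]\setminus\NF_x$ such that $[sv,sw]\subset\NF_x$ for all $0\le s<1$. By concavity $A(su)$ is bounded below, and so it is bounded as $s\to1$. Along the geodesic $\exp(tu)$, \eqref{Af} then gives $Y(1)=Z(1)A_1$, where $A_1$ is a limit point of $A(su)$. So the values at time $1$ of all Jacobi fields lie in the range of $Z(1)$. This is impossible, because $1$ is a conjugate time and $Z(1)$ is singular.
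\end{proof}

\section{Nahm's equations with a pole}\label{nahm}

Let $G$ be a compact connected semisimple Lie group with an invariant inner product on its Lie algebra $\g$. Write $e_1,e_2,e_3$ for the quaternions $i,j,k$. For a homomorphism $\rho:Sp(1)\to G$ put $\rho_a=d\rho(e_a/2)$, so that $[\rho_2,\rho_3]=\rho_1$. Consider $\g$-valued solutions on $(0,1]$ of Nahm's equations
\begin{equation}\label{Nahm}
\dot T_1+[T_0,T_1]=[T_2,T_3]\quad\text{and cyclic permutations},
\end{equation}
such that $T_0$ and $T_a+\rho_a/s$ remain bounded as $s\to0$. Let $F_\rho$ be the space of such solutions modulo gauge transformations equal to $1$ at both ends. We use the following result.

\begin{theorem}[\cite{B2}]\label{pole}
With the $L^2$ metric, $F_\rho$ is a complete hyperk\"ahler manifold. It is biholomorphic to $G^\cx\times S_\rho$, where $S_\rho$ is the Slodowy slice of $\rho$. The group $G$ acts freely by gauge transformations at $s=1$, with hyperk\"ahler moment map $-(T_1(1),T_2(1),T_3(1))$.
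\end{theorem}

The dimension of $S_\rho$ is the number of irreducible summands of $\g^\cx$ under $\rho$.

Signs will matter, so we fix conventions. We write $T=T_0+\sum T_a\otimes e_a$, and we use the $2$-forms $\langle(\cdot)e_a,\cdot\rangle$, both for $T$ and on $\quat^N$. The first moment map of an infinitesimal gauge transformation $\xi(s)$ vanishing near $0$ is then
$$
\int_0^1\langle\xi,\dot T_1+[T_0,T_1]-[T_2,T_3]\rangle\,ds-\langle\xi(1),T_1(1)\rangle .
$$
For $G\subset Sp(N)$ acting on $\quat^N$ from the left, the moment maps are given by $\langle\mu_a(v),\xi\rangle=\frac12\langle\xi ve_a,v\rangle$.

Let $\mathcal A$ be a space of real symmetric $N\times N$ matrices which contains $1$ and is closed under $(P,P')\mapsto PP'+P'P$. Then
$$
\g=\z\oplus\mathcal Ae_1\oplus\mathcal Ae_2\oplus\mathcal Ae_3,\qquad\z=[\mathcal A,\mathcal A],
$$
is a subalgebra of ${\mathfrak{sp}}(N)$; this is Tits' construction. It is perfect, hence semisimple, so it generates a compact group $G\subset Sp(N)$. We use the inner product $-\operatorname{Re}\tr\xi\xi'$. Choose a projection $c\in\mathcal A$ and put $\rho(q)=cq+(1-c)$, so that $\rho_a=ce_a/2$.

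Let $W$ be the hyperk\"ahler quotient of $F_\rho\times\quat^N$ by $G$. As $G$ is compact and acts freely, $W$ is a complete hyperk\"ahler manifold, with
\begin{equation}\label{dim}
\dim_\R W=4N-2(\dim G-\dim_\cx S_\rho).
\end{equation}
There is a unique gauge transformation, equal to $1$ at $s=0$, which makes $T_0=0$. In this gauge a point of $W$ is a vector $v\in\quat^N$ together with a solution of \eqref{Nahm} with the prescribed pole and with $T_a(1)=\mu_a(v)$. The solution is determined by $v$, so $v:W\to\quat^N$ is smooth and injective.

For $q\in Sp(1)$, rotate the triple $(T_1,T_2,T_3)$ by $e_a\mapsto qe_a\bar q$ and send $v$ to $v\bar q$. Then apply the constant gauge transformation given by the scalar matrix $q\in G$. The composite fixes $\sum\rho_a\otimes e_a$, so it preserves the boundary condition at $0$. We obtain a rotating action on $W$, under which $v\mapsto qv\bar q$.

For $v\in\R^N$, let $Q(v)$ be the orthogonal projection of $vv^T$ onto $\mathcal A$.

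\begin{proposition}\label{fix}
The fixed point set of this action is diffeomorphic to the set $X_c$ of those $v\in\R^N$ for which $Q(v)\le1$ and $c$ is the projection onto $\ker(Q(v)-1)$.
\end{proposition}
\begin{proof}
A point of $W$ is fixed if and only if $v$ is real. In that case $\mu_a(v)=-\frac12Q(v)e_a$. The substitution $T_0=0$, $T_a=-\frac12F(s)e_a$ with $F\in\mathcal A$ turns \eqref{Nahm} into $\dot F=-F^2$. So the solution with $T_a(1)=\mu_a(v)$ is given by
$$
F(s)=Q(v)\bigl(1+(s-1)Q(v)\bigr)^{-1}.
$$
It is regular on $(0,1]$ exactly when $Q(v)\le1$. Its residue at $0$ is then the projection onto $\ker(Q(v)-1)$. The formula also shows that the point of $W$ depends smoothly on $v\in X_c$.
\end{proof}

We now take $N=2l$ and define symmetric matrices by
$$
P_0(x,y)=(x,-y),\qquad P_{i+1}(x,y)=(E_i^Ty,E_ix),\quad i=0,\dots,m-1 .
$$
They satisfy $P_iP_j+P_jP_i=2\delta_{ij}$. Let $\mathcal A$ be the span of $1,P_0,\dots,P_m$. Then $\z$ is spanned by the products $P_iP_j$, $i<j$, and
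$$
Q(v)=\frac1{2l}\Bigl(|v|^2+\sum_i\langle P_iv,v\rangle P_i\Bigr),\qquad\langle P_{i+1}v,v\rangle=2\langle E_ix,y\rangle\quad\text{for }v=(x,y).
$$

\begin{proposition}\label{examples}
For $c=1$, $W$ is a complete hypercomplexification of $S(\mathcal E)$. For $c=\frac12(1+P_0)$, it is a complete hypercomplexification of $\mathcal E$.
\end{proposition}
\begin{proof}
If $c=1$, then
$$
X_c=\{|x|^2=|y|^2=l,\ \langle E_ix,y\rangle=0\}\simeq S(\mathcal E),
$$
which has dimension $2l-m-2$. Under $\rho$, the algebra $\g$ is the sum of the trivial representation $\z$ and of $m+2$ copies of $\im\quat$. So $\dim G-\dim S_\rho=2(m+2)$, and \eqref{dim} gives $\dim W=4\dim X_c$.

If $c=\frac12(1+P_0)$, then
$$
X_c=\{|x|^2=l,\ |y|^2<l,\ \langle E_ix,y\rangle=0\}.
$$
This is an open disc bundle of $\mathcal E$, of dimension $2l-m-1$. The subspace $c\im\quat$ of $\g$ is one irreducible summand of dimension $3$. The elements $(1-c)e_a$ and $P_iP_j$, $1\le i<j$, commute with $\rho$. The remaining $4m$ generators $P_ie_a$ and $P_0P_i$, $i\ge1$, are off-diagonal with respect to $c$, and $\rho$ acts on them by multiplying one block by $q$. They contribute $2m$ summands $\cx^2$ to $\g^\cx$. So $\dim G-\dim S_\rho=2+2m$, and again $\dim W=4\dim X_c$.
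\end{proof}

With Theorems \ref{A} and \ref{B}, this proves the first part of Theorem \ref{C}.

The curvature $\langle R(u,w)w,u\rangle$ of a bi-invariant metric is $\frac14|[u,w]|^2$, a sum of squares of bilinear forms in $(u,w)$. By O'Neill's formula, bases of Riemannian submersions inherit this property, which is known as strongly nonnegative curvature \cite{BM}. So the second part of Theorem \ref{C} follows from the next proposition. Related polynomials built from Clifford systems were shown not to be sums of squares by Ge and Tang \cite{GT}.

\begin{proposition}
Let $c=1$ and $m\ge5$, and let $\R^l$ be a sum of at least four irreducible modules. Then at some point the curvature of the fixed point set is not a sum of squares of bilinear forms.
\end{proposition}
\begin{proof}
We first identify the metric. The $Sp(1)$-invariant pairs $(T,v)$ representing fixed points have $T_a=-e_a/2s$, an arbitrary $\z$-valued $T_0$, and $v\in X_1$. The component of an invariant tangent vector along the gauge orbit is again invariant, so it is generated by a $\z$-valued gauge transformation. Let $K\subset G$ be the group generated by $\z$. Dividing first by the $K$-valued gauge transformations equal to $1$ at both ends, we see that the fixed point set is the Riemannian quotient $(K\times X_1)/K$. Here $K$ has a bi-invariant metric and $X_1\subset\R^{2l}$ has the induced one.

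Take four orthogonal irreducible submodules $U_1,\dots,U_4\subset\R^{2l}$ for $P_0,\dots,P_m$. Let $z=z_3+z_4$, where $z_j\in U_j$, $|z_j|^2=l$, $P_0z_3=z_3$ and $P_0z_4=-z_4$. Then $z\in X_1$. The normal space of $X_1$ at $z$ has the orthogonal basis $z,P_0z,\dots,P_mz$. So vectors $u\in U_1$ and $w\in U_2$ are tangent to $X_1$ at $z$, and they are horizontal. Since $\langle\zeta u,w\rangle=0$ for all $\zeta\in\z$, the O'Neill tensor vanishes on $(u,w)$. The Gauss equation now gives
\begin{equation}\label{curv}
2l\,\langle R(u,w)w,u\rangle=|u|^2|w|^2+\sum_i\langle P_iu,u\rangle\langle P_iw,w\rangle .
\end{equation}

Suppose that this equals $\sum_\alpha\langle\Omega_\alpha u,w\rangle^2$ for some linear maps $\Omega_\alpha:U_1\to U_2$. The right-hand side of \eqref{curv} vanishes whenever $P_iu=\pm u$ and $P_iw=\mp w$ for some $i$. Hence each $\Omega_\alpha$ preserves the eigenspaces of every $P_i$, and is a homomorphism of modules. By Schur's lemma these homomorphisms form a space of real dimension at most $4$. For $m\ge5$, the $+1$-eigenspace of $P_0$ in $U_2$ has dimension at least $8$. So there are unit vectors $u\in U_1$ and $w\in U_2$, both fixed by $P_0$, with $\langle\Omega_\alpha u,w\rangle=0$ for all $\alpha$. For them the right-hand side of \eqref{curv} equals $2$, a contradiction.
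\end{proof}

\begin{remark}\label{adams}
Let $l\ge32$ be divisible by $16$, and let $m$ be its Radon--Hurwitz number, so that $m\ge9$. By Adams' theorem \cite{Ad}, $\mathcal E$ has no nowhere vanishing section. It is not homogeneous either. Indeed, a compact connected group transitive on $S^{l-1}$ contains a transitive subgroup locally isomorphic to $SO(l)$, $SU(l/2)$ or $Sp(l/4)$. The isotropy group of this subgroup has no nontrivial real representation of dimension less than $l-4$. So every homogeneous bundle of rank $l-m$ is trivial.
\end{remark}

\section{The global twistor space}\label{twistor}

In this section $X$ is closed and its tube $M$ is entire. Then $M$ is Stein, because $|v|^2$ is a strictly plurisubharmonic exhaustion \cite{LSz}. We write $T^*M$ for the holomorphic cotangent bundle. It is Stein as well, and contains $T^*X$ as a maximal totally real submanifold.

Song \cite{So} showed that $g$ extends meromorphically to $M$. We need the corresponding statement for the dual metric.

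\begin{proposition}
The dual metric $g^{-1}$ extends to a holomorphic section $\Gamma$ of $S^2T^{1,0}M$.
\end{proposition}
\begin{proof}
It extends to a neighbourhood of $X$. Along a real geodesic the Wronskian identities give $\dot f=(Y^TY)^{-1}$, so that $g^{-1}=Y\dot fY^T$. By Proposition \ref{nev}, this formula continues $g^{-1}$ holomorphically along every complexified geodesic. We obtain a smooth tensor $\Gamma$ on $M$.

For holomorphic functions $a,b$ on $M$, the function $h=\Gamma(da,db)$ is holomorphic near $X$ and along each complexified geodesic. Its derivative in the direction of a variation of geodesics is therefore holomorphic in $t$. Denote these derivatives, for the columns $Y_k$ and $Z_j$, by $h_{Y_k}$ and $h_{Z_j}$. Since the $(1,0)$-parts satisfy $Z=Yf$, we have
$$
h_{Z_j}-\sum_kf_{kj}h_{Y_k}=\sum_k(\bar f_{kj}-f_{kj})\,\bar\partial h(\bar Y_k).
$$
The left-hand side is holomorphic for $\im t>0$, and the right-hand side vanishes near the real axis. So both vanish identically. As $\im f$ is invertible and the $Y_k$ form a frame, $\bar\partial h=0$. Since $M$ is Stein, $\Gamma$ is holomorphic.
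\end{proof}

Let $H=\frac12\Gamma(p,p)$, a holomorphic function on $T^*M$.

\begin{proposition}\label{flow}
The Hamiltonian flow $\Phi_t$ of $H$ is defined for all $t\in\cx$.
\end{proposition}
\begin{proof}
Along a real geodesic, the momentum $p(t)$ takes constant values on the columns of $Y$. So it extends holomorphically off $\R$ by Proposition \ref{nev}, and near $\R$ as $\Gamma^{-1}\dot\gamma$. Hence the orbit of every point of $T^*X$ is defined on all of $\cx$.

The rest is a standard potential-theoretic argument, cf.\ \cite{Su}. For a holomorphic function $F$ on $T^*M$, expand $F\circ\Phi_t=\sum F_kt^k$. By the local existence of the flow and Cauchy's estimates, the plurisubharmonic functions $u_k=\frac1k\log|F_k|$ are locally uniformly bounded above. They tend to $-\infty$ on $T^*X$, which is not pluripolar.

Suppose that they do not tend to $-\infty$ locally uniformly. Then a subsequence converges in $L^1_{\rm loc}$ to a plurisubharmonic function $u\not\equiv-\infty$. Its upper limit equals $u$ outside a pluripolar set \cite{BT}, which makes $T^*X$ pluripolar, a contradiction. So the series converges on $\cx\times T^*M$. Now apply this to the coordinates of a closed embedding of $T^*M$ in some $\cx^k$.
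\end{proof}

We can therefore glue two copies of $\cx\times T^*M$ over $\cx^*$ by
$$
(\zeta,w)\mapsto\bigl(\zeta^{-1},\ \zeta^{-2}\Phi_{-1/\zeta}(w)\bigr),
$$
where scalars act on the fibres of $T^*M$. Near $X$, after identifying vectors with covectors by means of $\Gamma$, this is the transition function of \cite{B1}. The following proposition completes the proof of Theorem \ref{D}.

\begin{proposition}
Both $T^*M$ and $M$ are Oka manifolds.
\end{proposition}
\begin{proof}
Let $\mathcal G$ be the group generated by the maps $\Phi_t$ and by the translations $p\mapsto p+da$, where $a$ is holomorphic on $M$. Consider the complete holomorphic vector fields which generate these maps, together with all their images under $\mathcal G$. The set $\Sigma$ on which they fail to span the tangent space is $\mathcal G$-invariant. The translations act transitively on each fibre, so $\Sigma$ is a union of fibres.

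At a point $(x,0)$ with $x\in X$, the translation fields span the vertical space. The flow $\Phi_t$ fixes this point, and its differential is $(\delta x,\delta p)\mapsto(\delta x+t\Gamma\delta p,\delta p)$, with $\Gamma$ invertible. So $\Sigma$ does not meet the fibres over $X$. Every point of $M$ is $\gamma(i)$ for a real geodesic $\gamma$, so every fibre meets $\Phi_i(T^*X)$. Hence $\Sigma$ is empty.

A Stein manifold whose tangent spaces are spanned by complete holomorphic vector fields is Oka, and a holomorphic retract of an Oka manifold is Oka \cite{Fo}. This applies to $T^*M$ and to its zero section.
\end{proof}

\end{document}
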